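\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{condition}[theorem]{Condition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Aut}{Aut}

\begin{document}
\title[Rational curves on Calabi-Yau manifolds]{Collapsing of integral K\"ahler classes and rational curves on Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every simply connected Calabi-Yau threefold with $b_2\geq 2$ contains a rational curve, and that Morrison's conjecture on the nef cone holds when $b_2=2$. First, near an irrational boundary ray of the nef cone on which the volume vanishes and the second Chern class does not, we find integral K\"ahler classes which collapse in the sense of Seshadri constants. Then we show that this collapsing takes place along a fibration by elliptic curves, K3 surfaces or abelian surfaces. The argument also gives a criterion for the existence of rational curves in all higher dimensions.
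\end{abstract}
\maketitle

\section{Introduction}

By a Calabi-Yau $n$-manifold we mean a simply connected complex projective manifold $X$ of dimension $n$ with trivial canonical bundle. We write $N^1(X)_{\mathbb R}$ for the space of real divisor classes, and $\rho(X)$ for its dimension. If $n=3$, then $\rho(X)=b_2(X)$.

A long-standing conjecture says that every Calabi-Yau manifold contains a rational curve. For K3 surfaces this is the theorem of Bogomolov and Mumford (cf. \cite{MM}). For threefolds it was proved by Wilson \cite{Wi} when $b_2>19$, and by Heath-Brown and Wilson \cite{HW} when $b_2>13$. To our knowledge, the latter is the best bound that requires no further hypothesis. Other results start from a special divisor. Peternell \cite{Pe} and Oguiso \cite{Og1} treated threefolds with a non-zero effective divisor which is not ample. Diverio and Ferretti \cite{DF} treated threefolds with $b_2>4$ and a non-zero nef divisor which is not ample; see also \cite{LS}. In higher dimensions, rational curves were found on elliptic Calabi-Yau manifolds in \cite{DFM}.

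The difficulty for small $b_2$ is that the boundary of the nef cone might be a piece of the cubic $\{D^3=0\}$ without rational rays. Then there is no line bundle to which a semiampleness theorem could be applied. The same difficulty arises in the cone conjecture of Morrison \cite{Mo}, which predicts a rational polyhedral fundamental domain for the action of $\Aut(X)$ on the convex hull of the rational nef classes. For a Calabi-Yau threefold with $b_2=2$, Oguiso \cite{Og2} proved that $\Aut(X)$ is finite. In this case the conjecture thus says that both boundary rays of the nef cone are rational (see also \cite{LP}).

Collapsing is another source of subvarieties. In \cite{Zh}, Y.~Zhang constructed special lagrangian fibrations on certain regions of bounded curvature and small injectivity radius, for Ricci-flat metrics with integral K\"ahler class. Integrality is decisive there: a period of the K\"ahler form over a collapsed cycle is a small integer, and so it is zero. Conversely, he showed that calibrated submanifolds of small volume force collapsing. Such fibrations are now known to exist on most of the volume near any polarized maximal degeneration \cite{BL,Li}, and this has led to the semiampleness of nef line bundles on hyperk\"ahler manifolds \cite{EM,OA}. In this paper we fix the complex structure, move an integral K\"ahler class, and study holomorphic subvarieties of small volume.

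A \emph{non-trivial contraction} of $X$ is a surjective morphism with connected fibres onto a normal projective variety, which is neither constant nor an isomorphism. Our first result is the following.

\begin{theorem}\label{t1}
Every Calabi-Yau threefold $X$ with $b_2(X)\geq 2$ contains a rational curve, and admits a non-trivial contraction.
\end{theorem}

\begin{remark}
In particular, a Calabi-Yau threefold with a non-zero nef class which is not ample contains a rational curve. This is the conjecture of Oguiso studied in \cite{DF}. The existence of rational curves when $b_2=1$ is not settled here.
\end{remark}

Theorem \ref{t1} is a special case of a statement in any dimension.

\begin{theorem}\label{t2}
Let $X$ be a Calabi-Yau $n$-manifold, $n\geq 3$. Assume that some class $D\in N^1(X)_{\mathbb R}$ is nef, is not ample, and satisfies
$$c_2(X)\cdot D^{n-2}\neq 0 .$$
Then $X$ contains a rational curve, and admits a non-trivial contraction.
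\end{theorem}

\begin{corollary}\label{c1}
Let $X$ be a Calabi-Yau $n$-manifold with $n\geq 3$ and $\rho(X)\geq 2$. If the polynomial $D\mapsto D^n$ on $N^1(X)_{\mathbb R}$ is irreducible over $\mathbb Q$, then $X$ contains a rational curve.
\end{corollary}

Our next result concerns the cone conjecture.

\begin{theorem}\label{t3}
Let $X$ be a Calabi-Yau $n$-manifold with $n\geq 3$ and $\rho(X)=2$. Then any boundary ray $\mathbb R_{\geq0}D$ of the nef cone with $c_2(X)\cdot D^{n-2}\neq0$ is rational. If $n=3$, both boundary rays are rational, and so Morrison's conjecture holds for the nef cone of $X$.
\end{theorem}

\begin{remark}
We make no claim about the movable cone, or about the effectivity of a ray on which $c_2(X)$ vanishes.
\end{remark}

These theorems come from the construction of a fibration. An \emph{almost holomorphic fibration} is a dominant rational map $f:X\dashrightarrow T$ to a projective variety, $0<\dim T<n$, which restricts to a proper morphism with connected fibres between non-empty Zariski open subsets of $X$ and $T$. Its general fibre is smooth and has trivial normal bundle.

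\begin{theorem}\label{t4}
Let $X$ be a projective manifold of dimension $n\geq3$ with trivial canonical bundle, and let $D\in N^1(X)_{\mathbb R}$ be a nef class such that
\begin{itemize}
\item[i)] $D^n=0$ and $c_2(X)\cdot D^{n-2}\neq 0$,
\item[ii)] $D$ lies in a two-dimensional rational subspace of $N^1(X)_{\mathbb R}$ which contains an ample class.
\end{itemize}
Then $X$ admits an almost holomorphic fibration whose general fibre is an elliptic curve, a K3 surface or an abelian surface.
\end{theorem}

\begin{remark}
The main point is that $D$ may be irrational. For rational $D$, see \cite{Wi,Og1} when $n=3$, and \cite{Ko} when $D^{n-1}\neq0$. The condition on $c_2$ cannot be dropped, as simple abelian varieties with $\rho\geq2$ show.
\end{remark}

As in \cite{Zh}, collapsing leads to a fibration, but here no pointwise curvature bound is available. The analogue of the squared injectivity radius is the Seshadri constant $\varepsilon(A)$ at a very general point. We approximate the ray of $D$ by integral K\"ahler classes $A_k$ for which $c_2(X)\cdot A_k^{n-2}$ is comparable to the volume $A_k^n\to\infty$. If $\varepsilon(A_k)$ were large, then $A_k$ would have hardly more sections than a line bundle of the same volume on a flat torus, contradicting Riemann-Roch. So $\varepsilon(A_k)$ stays bounded, which is what we mean by collapsing. We then show that the subvarieties of small volume are the fibres of a rational map. When they are surfaces, they are made disjoint by a step resembling one in \cite[\S3]{Zh}: a certain intersection number is a small integer, and so it is zero.

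Several tools come from other works. Diophantine approximation was combined with Riemann-Roch on Calabi-Yau threefolds in \cite{Wi,HW}. The relation between Seshadri constants and Newton-Okounkov bodies is studied in \cite{KL}, and other effective bounds for $h^0$ by the volume are in \cite{YZ}. The differentiation argument in \S4 is that of Ein, K\"uchle and Lazarsfeld \cite{EKL}, related to Nadel's \cite{Nad}. That small Seshadri constants produce rational maps is due to Nakamaye \cite{Nak} and Hwang and Keum \cite{HK}.

Finally, we use the argument in the opposite direction. When $b_2=1$ there is no fibration, hence no collapsing, and the second Chern class must be small.

\begin{theorem}\label{t5}
Let $X$ be a Calabi-Yau threefold with $b_2(X)=1$ and ample generator $H$, and assume that $R=(H^3)^{1/3}>1$. Then
$$c_2(X)\cdot H\leq 2R^3\left(\Big(\frac{R+5}{R-1}\Big)^3-1\right).$$
The right hand side is asymptotic to $36\,(H^3)^{2/3}$ as $H^3\to\infty$.
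\end{theorem}

The paper is arranged as follows. The results that we quote are collected in \S2. In \S3 we construct the classes $A_k$ and prove that they collapse. In \S4 we obtain fibrations from the collapsing. Theorems \ref{t1}, \ref{t2}, \ref{t3}, \ref{t4} and Corollary \ref{c1} are proved in \S5, and Theorem \ref{t5} in \S6.

\section{Preliminaries}

Throughout, $X$ is a complex projective manifold of dimension $n\geq3$.

\subsection{Very general points}
Fix a countable algebraically closed field $\mathbb K\subset\mathbb C$ over which $X$ is defined, together with line bundles generating the N\'eron-Severi group. Each integral class will be represented by a line bundle defined over $\mathbb K$.

We call $x\in X$ \emph{very general} if it lies in no proper closed subset defined over $\mathbb K$. An irreducible subvariety is \emph{moving} if it contains a very general point. In that case its very general points form the complement of countably many proper closed subsets, and so they are dense in it.

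The group $\Aut(\mathbb C/\mathbb K)$ acts on points, subvarieties and sections of our line bundles, and preserves multiplicities and degrees. It is transitive on very general points. Hence a statement about multiplicities and degrees which holds at one very general point holds at all of them. We refer to this as \emph{conjugation}.

\subsection{Seshadri constants and successive minima}
Let $A$ be an ample line bundle, and let $x$ be very general. The Seshadri constant is
$$\varepsilon(A)=\inf_{\Gamma\ni x}\frac{A\cdot\Gamma}{\mult_x\Gamma},$$
where $\Gamma$ runs over irreducible curves. Denote by $|A|_{\mathbb Q}$ the set of $\mathbb Q$-divisors $\frac1mE$ with $E\in|mA|$, $m\geq1$. For $t\geq0$, put
$$B(x,t)=\bigcap\{\,{\rm Supp}\,\Delta \mid \Delta\in|A|_{\mathbb Q},\ \mult_x\Delta>t\,\},$$
the empty intersection being $X$. The successive minima of $A$ are
$$\tau_j(A)=\inf\{t\geq0\mid \dim_xB(x,t)\geq j\},\qquad j=1,\dots,n.$$
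They satisfy $\tau_1\leq\dots\leq\tau_n$. (In \cite{AI} they are numbered in the reverse order.) None of these numbers depends on $x$.

\begin{theorem}\label{p1}
For any ample line bundle $A$,
\begin{itemize}
\item[i)] {\rm(\cite{EKL})} $\varepsilon(A)\geq 1/n$,
\item[ii)] {\rm(\cite{AI})} $A^n\leq n!\,\tau_1(A)\cdots\tau_n(A)$,
\item[iii)] {\rm(\cite[Theorem 5.1.17]{La})} if $0<t<\varepsilon(A)$ and $m\gg1$, the sections of $mA$ generate all jets of order $\lfloor tm\rfloor$ at $x$.
\end{itemize}
\end{theorem}

\subsection{Volumes}
Choose local coordinates and a trivialization of $A$ at $x$. Order the monomials first by total degree and then lexicographically. For $0\neq s\in H^0(X,mA)$, let $\nu(s)\in\mathbb N^n$ be the exponent of the smallest monomial in the Taylor series of $s$. Then $\nu$ takes exactly $h^0(X,mA)$ values on $H^0(X,mA)\setminus\{0\}$. The Newton-Okounkov body $P(A)\subset\mathbb R^n$ is the closure of the set of all $\nu(s)/m$.

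\begin{theorem}[\cite{LM}, \cite{KK}]\label{p2}
The set $P(A)$ is compact and convex, and its Euclidean volume is $A^n/n!$.
\end{theorem}

We also need Siu's criterion for bigness.

\begin{theorem}[{\cite[Theorem 2.2.15]{La}}]\label{p3}
If $\xi$ and $\eta$ are nef rational classes on an irreducible projective variety of dimension $d$, and $\xi^d>d\,\xi^{d-1}\cdot\eta$, then $\xi-\eta$ is big.
\end{theorem}

\subsection{Manifolds with trivial canonical bundle}

\begin{theorem}\label{p4}
Assume that $K_X$ is trivial, and let $H$ be an ample class.
\begin{itemize}
\item[i)] {\rm(\cite{Ya})} We have $c_2(X)\cdot H^{n-2}\geq0$, and the inequality is strict if $X$ is simply connected.
\item[ii)] {\rm(\cite[Theorem 3.7]{KM})} If an effective $\mathbb Q$-divisor $E$ is negative on an extremal ray of the closed cone of curves, then this ray is spanned by a rational curve, and can be contracted.
\item[iii)] {\rm(\cite{Ka})} A nef effective divisor $E$ whose Iitaka dimension equals its numerical dimension is semiample.
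\item[iv)] {\rm(\cite{Ko})} If $L$ is a nef line bundle with $L^n=0$, $L^{n-1}\cdot H>0$ and $c_2(X)\cdot L^{n-2}>0$, then $X$ admits a morphism whose general fibre is an elliptic curve.
\end{itemize}
\end{theorem}

The number in i) is a positive multiple of the squared $L^2$-norm of the curvature of the Ricci-flat metric in the class $H$. In ii) and iii), the quoted theorems are applied to the klt pair $(X,\eta E)$ with $0<\eta\ll1$.

\section{The collapsing sequence}

We begin with the count of sections mentioned in the introduction.

\begin{lemma}\label{l31}
For any ample line bundle $A$,
$$h^0(X,A)\leq\Big(1+\frac{n}{\varepsilon(A)}\Big)^n\frac{A^n}{n!}.$$
\end{lemma}

\begin{proof}
Let $Q=\{u\in\mathbb R^n_{\geq0}\mid\sum u_i\leq1\}$. By Theorem \ref{p1} iii), $\varepsilon(A)Q\subset P(A)$. There are $h^0(X,A)$ distinct cubes $\nu(s)+[0,1]^n$ with $0\neq s\in H^0(X,A)$, and their interiors are disjoint. Since $[0,1]^n\subset nQ$ and $P(A)$ is convex, they all lie in
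$$P(A)+\frac{n}{\varepsilon(A)}P(A)=\Big(1+\frac n{\varepsilon(A)}\Big)P(A).$$
Now compare volumes, using Theorem \ref{p2}.
\end{proof}

We shall work with the following sequences.

\begin{condition}\label{cond}
The canonical bundle of $X$ is trivial, $A_k$ are ample line bundles, and $r_k\to\infty$ are real numbers such that
\begin{itemize}
\item[i)] $A_k/r_k$ converges in $N^1(X)_{\mathbb R}$ to a class $D$ with $c_2(X)\cdot D^{n-2}>0$,
\item[ii)] $A_k^n\leq Cr_k^{n-2}$.
\end{itemize}
\end{condition}

Here and below, $c$ and $C$ are positive constants independent of $k$, which may change from line to line.

\begin{lemma}\label{l32}
Let $X$ and $D$ be as in Theorem \ref{t4}, and let $H$ be an ample line bundle whose class lies in the given rational plane. If the ray of $D$ is irrational, or if $D^{n-1}\cdot H=0$, then there is a sequence satisfying Condition \ref{cond} with limit $D$.
\end{lemma}

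\begin{proof}
Since $D$ is a limit of ample classes, Theorem \ref{p4} i) gives $c_2(X)\cdot D^{n-2}>0$. The classes $D$ and $H$ form a basis of the plane, and the integral classes form a lattice in it.

Assume that the ray of $D$ is irrational. The convergents of the continued fraction of its slope lie alternately on the two sides of the ray. Those on the side of $H$ give integral classes
$$A_k=r_kD+\delta_kH,\qquad r_k\to\infty,\qquad 0<\delta_k\leq C/r_k.$$
They are ample. As $D^n=0$, we have $A_k^n\leq Cr_k^{n-1}\delta_k\leq Cr_k^{n-2}$.

If the ray is rational and $D^{n-1}\cdot H=0$, choose $r_k\to\infty$ with $r_kD$ integral, and take $A_k=r_kD+H$.
\end{proof}

\begin{proposition}\label{p33}
Under Condition \ref{cond}, for $k\gg1$,
$$\varepsilon(A_k)\leq C\qquad\text{and}\qquad A_k^n\geq c\,r_k^{n-2}.$$
\end{proposition}

\begin{proof}
Kodaira vanishing and the Riemann-Roch formula give
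$$h^0(X,A_k)=\frac{A_k^n}{n!}+\frac{c_2(X)\cdot A_k^{n-2}}{12\,(n-2)!}+O(r_k^{n-3}).$$
Together with Lemma \ref{l31}, this shows that for $k\gg1$,
$$c\,r_k^{n-2}\leq\left(\Big(1+\frac n{\varepsilon(A_k)}\Big)^n-1\right)A_k^n .$$
The first assertion follows from $A_k^n\leq Cr_k^{n-2}$, and the second from $\varepsilon(A_k)\geq1/n$.
\end{proof}

\section{Fibrations by small subvarieties}

The goal of this section is to convert Proposition \ref{p33} into a fibration. At first $A$ is any ample line bundle. For any $z\in X$ and $t\geq0$, define
$$\Sigma(z,t)=\{y\in X\mid \mult_y\Delta\geq\mult_z\Delta-t\ \text{ for all }\Delta\in|A|_{\mathbb Q}\}.$$
This is a Zariski closed set containing $z$. It plays the role of a metric ball. Directly from the definitions,
\begin{equation}\label{e1}
y\in\Sigma(z,t)\ \Longrightarrow\ \Sigma(y,t')\subset\Sigma(z,t+t'),
\end{equation}
and, for very general $x$,
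\begin{equation}\label{e2}
\Sigma(x,t)\subset B(x,t')\qquad\text{if } t\leq t'.
\end{equation}

The next lemma is a form of the differentiation lemma of \cite{EKL}. We give the proof because it matters that $z$ is an arbitrary point of the curve.

\begin{lemma}\label{l41}
If $\Gamma$ is a moving irreducible curve and $z\in\Gamma$, then
$$\Gamma\subset\Sigma\Big(z,\frac{A\cdot\Gamma}{\mult_z\Gamma}\Big).$$
\end{lemma}

\begin{proof}
Let $\partial$ be a $\mathbb K$-linear derivation of $\mathbb C$. It acts on the space $H^0(X,mA)=H^0(X_{\mathbb K},mA)\otimes_{\mathbb K}\mathbb C$ through the second factor. In the same way it acts as a derivation of every local ring of the scheme $X$, and the two actions agree in trivializations defined over $\mathbb K$. By the Leibniz rule, $\partial$ lowers the multiplicity of a section at any point by at most one.

Let $\mathcal O$ be the local ring at the generic point of $\Gamma$, with maximal ideal $\mathfrak m$ and residue field $\kappa$. Since $\Gamma$ is moving, $\mathcal O$ is a localization of $\mathbb K(X)\otimes_{\mathbb K}\mathbb C$. In characteristic zero the natural map
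$$\mathfrak m/\mathfrak m^2\longrightarrow\Omega_{\mathcal O/\mathbb K(X)}\otimes_{\mathcal O}\kappa=\Omega_{\mathbb C/\mathbb K}\otimes_{\mathbb C}\kappa$$
is injective. Hence the linear forms on $\mathfrak m/\mathfrak m^2$ induced by the derivations $\partial$ span the dual space over $\kappa$. The map $\mathfrak m^j/\mathfrak m^{j+1}\to\mathfrak m^{j-1}/\mathfrak m^j$ induced by $\partial$ is the corresponding directional derivative of polynomials. Therefore, if a section $s$ has multiplicity $j>0$ along $\Gamma$, then some $\partial s$ has multiplicity exactly $j-1$ along $\Gamma$.

Now let $0\neq s\in H^0(X,mA)$ and $j=\mult_\Gamma s$. After $j$ steps we obtain $s'\in H^0(X,mA)$ which does not vanish identically on $\Gamma$, and which satisfies $\mult_zs'\geq\mult_zs-j$. Thus
$$mA\cdot\Gamma\geq(\mult_zs-j)\mult_z\Gamma .$$
Since $\mult_ys\geq j$ for every $y\in\Gamma$, the lemma follows.
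\end{proof}

By a fibre of a rational map we mean a fibre of its graph, viewed as a subset of $X$.

\begin{lemma}\label{l42}
Let $x$ be very general, and assume that
$$\dim_x\Sigma(x,t)=\dim_x\Sigma(x,2t)=e,\qquad 0<e<n .$$
Then $\Sigma(x,t)$ has a unique $e$-dimensional component $V_x$ through $x$. Moreover, there is a dominant rational map $f:X\dashrightarrow T$ to a projective variety, defined over $\mathbb K$, whose fibre over $f(x)$ is $V_x$.
\end{lemma}

\begin{proof}
Let $V$ be an $e$-dimensional component of $\Sigma(x,t)$ through $x$. It is also a component of $\Sigma(x,2t)$. Let $y\in V$ be a very general point lying on no other component of $\Sigma(x,2t)$. Such points are dense in $V$. By (\ref{e1}) we have $\Sigma(y,t)\subset\Sigma(x,2t)$, and by conjugation $\dim_y\Sigma(y,t)=e$. So $V$ is the only $e$-dimensional component of $\Sigma(y,t)$ through $y$. By conjugation, uniqueness holds at every very general point. We have also shown that $V_y=V_x$ for a dense set of points $y\in V_x$.

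By uniqueness, the Chow point $[V_x]$ is fixed by $\Aut(\mathbb C/\mathbb K(x))$, and so it is rational over $\mathbb K(x)\cong\mathbb K(X)$. This defines a dominant rational map $f$ over $\mathbb K$, to a subvariety $T$ of the Chow variety, with $f(y)=[V_y]$ for all very general $y$. It is constant on $V_x$. Conversely, $f(x)$ is a very general point of $T$, so every component of the fibre over it is moving. A very general point $y$ of this fibre satisfies $y\in V_y=V_x$. Hence the fibre is $V_x$.
\end{proof}

\begin{proposition}\label{p43}
Let $\lambda>\varepsilon(A)$, and let $x$ be very general. Then one of the following holds.
\begin{itemize}
\item[a)] There is an almost holomorphic fibration of $X$ whose general fibre is a curve $\Gamma$ with $A\cdot\Gamma<\lambda$.
\item[b)] $\dim_x\Sigma(x,2\lambda)\geq2$.
\end{itemize}
\end{proposition}

\begin{proof}
Assume that b) fails. Choose an irreducible curve $\Gamma$ through $x$ with $A\cdot\Gamma<\lambda\mult_x\Gamma$. By Lemma \ref{l41}, $\Gamma\subset\Sigma(x,\lambda)$. So Lemma \ref{l42} applies with $t=\lambda$ and $e=1$, and gives a map $f:X\dashrightarrow T$ whose fibre over $b=f(x)$ is $\Gamma$. By generic smoothness, $x$ is a smooth point of $\Gamma$. Hence $A\cdot\Gamma<\lambda$.

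Let $G\subset X\times T$ be the graph of $f$. The points of $T$ whose fibres meet the indeterminacy locus form a closed set. It therefore suffices to show that $f$ is defined at every point of $\Gamma$.

Suppose that $f$ is not defined at $z\in\Gamma$. By Zariski's main theorem, the fibre of $G\to X$ over $z$ is connected and has positive dimension. It contains $(z,b)$, so there is an irreducible curve $T_1\subset T$ through $b$ with $\{z\}\times T_1\subset G$. All but countably many $b'\in T_1$ are very general in $T$. For these, the fibre $\Gamma_{b'}$ is a conjugate of $\Gamma$. It is thus a moving irreducible curve of degree less than $\lambda$, and it passes through $z$. By Lemma \ref{l41} and (\ref{e1}),
$$\Gamma_{b'}\subset\Sigma(z,\lambda)\subset\Sigma(x,2\lambda).$$
Let $G_1$ be the two-dimensional component of $G\times_TT_1$ which dominates $T_1$. Its fibre over $b$ is a curve contained in $\Gamma$, hence equal to $\Gamma$. So the image of $G_1$ in $X$ is an irreducible surface through $x$ contained in $\Sigma(x,2\lambda)$. This contradicts the failure of b).
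\end{proof}

We now return to a sequence satisfying Condition \ref{cond}. By Proposition \ref{p33}, we can fix $\lambda$ with $\lambda>\varepsilon(A_k)$ for all $k$. Fix also a very ample line bundle $H$ and a very general point $x$. We write $\Sigma_k$ and $B_k$ for the sets attached to $A_k$.

\begin{lemma}\label{l44}
If $k\gg1$ and $\dim_x\Sigma_k(x,2\lambda)\geq2$, then there is a dominant rational map $f_k:X\dashrightarrow T_k$ whose general fibre is an irreducible surface $S_k$ with
$$A_k^2\cdot S_k\leq C,\qquad H^2\cdot S_k\leq C.$$
\end{lemma}

\begin{proof}
By (\ref{e2}), $\tau_1(A_k)\leq\tau_2(A_k)\leq2\lambda$. Every $\Delta\in|A_k|_{\mathbb Q}$ satisfies $\mult_x\Delta\leq A_k\cdot H^{n-1}$, so $\tau_n(A_k)\leq Cr_k$. By Proposition \ref{p33} and Theorem \ref{p1} ii),
$$c\,r_k^{n-2}\leq A_k^n\leq C\,\tau_3(A_k)\,r_k^{n-3}.$$
Thus $t_k=\tau_3(A_k)/2$ satisfies $t_k\geq c\,r_k$, and $\dim_xB_k(x,t_k)\leq2$. For $k\gg1$ we have
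$$\Sigma_k(x,2\lambda)\subset\Sigma_k(x,4\lambda)\subset B_k(x,t_k),$$
so all three sets have dimension two at $x$. Lemma \ref{l42} gives the map $f_k$. Its fibre $S_k$ over $f_k(x)$ is a component of each of the three sets.

By Noetherianity, there is an $m$ such that $B_k(x,t_k)$ is the base locus of the linear system
$$\mathfrak d=\{E\in|mA_k|\ :\ \mult_xE>mt_k\}.$$
Put $\mu=t_k-2\lambda\geq c\,r_k$. Since $S_k\subset\Sigma_k(x,2\lambda)$, each member of $\mathfrak d$ has multiplicity at least $m\mu$ along $S_k$.

We construct effective cycles $Z_i$ of codimension $i$, for $0\leq i\leq n-2$, all of whose components contain $S_k$. Start with $Z_0=X$. If $i<n-2$, no component of $Z_i$ lies in the base locus of $\mathfrak d$, because $S_k$ is a component of that locus. So a general $E\in\mathfrak d$ meets $Z_i$ properly. Let $Z_{i+1}$ be obtained from the cycle $E\cdot Z_i$ by discarding the components which do not contain $S_k$. By induction, for any nef class $N$,
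$$\mult_{S_k}Z_i\geq(m\mu)^i,\qquad N^2\cdot A_k^{n-2-i}\cdot Z_i\leq m^i\,N^2\cdot A_k^{n-2}.$$
For $i=n-2$ this gives
$$\mu^{n-2}\,N^2\cdot S_k\leq N^2\cdot A_k^{n-2}.$$
Both for $N=A_k$ and for $N=H$, the right hand side is at most $Cr_k^{n-2}$.
\end{proof}

It remains to separate the surfaces from each other. Here we use integrality.

\begin{lemma}\label{l45}
Let $f:X\dashrightarrow T$ be a dominant rational map to a projective variety, whose general fibre is an irreducible surface $S$. If $A_k^2\cdot S$ is bounded, then $f$ is an almost holomorphic fibration.
\end{lemma}

\begin{proof}
Choose a birational morphism $\pi:X'\to X$ from a projective manifold such that $g=f\circ\pi$ is a morphism. Let $M$ be very ample on $T$, and put $L'=g^*M$ and $L=\pi_*L'$. We denote the pull-backs of $A_k$ and $H$ to $X'$ by the same letters. Set
$$a_i=A_k^{n-i}\cdot L'^{\,i}\quad(0\leq i\leq n-2),\qquad \mu_i=\frac{a_i}{(n-i)\,a_{i+1}}\quad(0\leq i\leq n-3).$$
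These numbers are positive. We have $a_0\geq c\,r_k^{n-2}$ and $a_{n-2}=(M^{n-2})(A_k^2\cdot S)\leq C$. Hence
\begin{equation}\label{e3}
\mu_0\mu_1\cdots\mu_{n-3}\geq c\,r_k^{n-2}.
\end{equation}

For $i\leq n-3$, the intersection of $i$ general members of $g^*|M|$ is irreducible by Bertini's theorem. By Theorem \ref{p3}, the class $A_k-\mu_iL'$ is pseudoeffective on it. Intersecting with $H^{n-i-1}$, we find
$$\mu_i\leq\frac{A_k\cdot H^{n-i-1}\cdot L'^{\,i}}{H^{n-i-1}\cdot L'^{\,i+1}}\leq Cr_k .$$
Then (\ref{e3}) implies $\mu_0\geq c\,r_k$.

Pushing forward, $A_k-\mu_0L$ is pseudoeffective on $X$. No effective divisor contains the general fibre, so $A_k\cdot S$ is non-negative on pseudoeffective classes. Thus, for $k\gg1$,
$$0\leq L\cdot A_k\cdot S\leq\frac{A_k^2\cdot S}{\mu_0}\leq\frac C{r_k}<1 .$$
Since $L\cdot A_k\cdot S$ is an integer, it is zero.

A general member $E$ of the linear system $\pi_*g^*|M|$ does not contain $S$. As $E$ is a Cartier divisor and $A_k$ is ample, $E\cdot A_k\cdot S=0$ forces $E\cap S=\emptyset$. But $E$ contains the indeterminacy locus of $f$. So the general fibre misses this locus.
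\end{proof}

\begin{proposition}\label{p46}
Assume Condition \ref{cond}. After passing to a subsequence, there are $e\in\{1,2\}$ and almost holomorphic fibrations of $X$ whose general fibres $F_k$ have dimension $e$ and satisfy $A_k^e\cdot F_k\leq C$.
\end{proposition}

\begin{proof}
If case a) of Proposition \ref{p43} holds for infinitely many $k$, we are done with $e=1$. Otherwise Lemma \ref{l44} applies for all $k\gg1$. The surfaces $S_k$ have bounded degree with respect to $H$, so they represent finitely many homology classes. Pass to a subsequence on which the class is constant, and fix one of the maps $f_k$. Its general fibre $S$ satisfies $A_k^2\cdot S\leq C$ along the whole subsequence. Now apply Lemma \ref{l45}.
\end{proof}

\section{Proof of Theorems \ref{t1}, \ref{t2}, \ref{t3} and \ref{t4}}

\begin{proof}[Proof of Theorem \ref{t4}]
Let $H$ be as in Lemma \ref{l32}. If the ray of $D$ is rational and $D^{n-1}\cdot H>0$, apply Theorem \ref{p4} i) and iv). In all other cases, Lemma \ref{l32} and Proposition \ref{p46} give an almost holomorphic fibration with fibres of dimension one or two. By adjunction, its general fibre has trivial canonical bundle. So it is an elliptic curve, a K3 surface or an abelian surface.
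\end{proof}

To pass from fibrations to rational curves, we need two lemmas.

\begin{lemma}\label{l51}
Assume that $K_X$ is trivial and that every effective divisor on $X$ is nef. Then any almost holomorphic fibration $f:X\dashrightarrow T$ has the same general fibres as a non-trivial contraction $\varphi:X\to Y$.
\end{lemma}

\begin{proof}
Let $e$ be the dimension of the general fibre, and let $L$ be a general member of the linear system without fixed part which defines $f$. Then $L$ is nef, it is disjoint from the general fibre, and its Iitaka dimension is at least $n-e$.

Let $H$ be very ample. The intersection of $e-1$ general members of $|H|$ is covered by curves of $L$-degree zero, so $L$ is not big on it. Thus $L^{n-e+1}\cdot H^{e-1}=0$, and the numerical dimension of $L$ is at most $n-e$. By Theorem \ref{p4} iii), $L$ is semiample. The associated contraction has a base of dimension $n-e$ and contracts the general fibres of $f$. These are therefore its general fibres.
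\end{proof}

For threefolds and for elliptic fibrations, the next lemma is contained in \cite{Pe,Og1,DFM}.

\begin{lemma}\label{l52}
Let $X$ be a Calabi-Yau manifold, and let $\varphi:X\to Y$ be a non-trivial contraction whose general fibre $F$ is an abelian variety of dimension $e>0$. Then $X$ contains a rational curve.
\end{lemma}

\begin{proof}
Assume that it does not. By Theorem \ref{p4} ii), every effective divisor is nef. Also, every rational map from a smooth variety to $X$ is a morphism (cf. \cite[\S1.1]{KM}).

Let $Y^\circ\subset Y$ be a smooth dense open subset over which $\varphi$ is smooth, and let $X^\circ=\varphi^{-1}(Y^\circ)$. The map $\pi_1(X^\circ)\to\pi_1(Y^\circ)$ is onto. Since $X$ is simply connected, $\pi_1(X^\circ)$ is normally generated by small loops around the prime divisors $E\subset X\setminus X^\circ$. We shall show that each such loop acts trivially on $H^1(F,\mathbb Q)$. Then the whole monodromy is trivial, and $H^1(X,\mathbb Q)\to H^1(F,\mathbb Q)$ is onto by Deligne's invariant cycle theorem \cite[4.1.1]{De}. This is absurd.

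First, $\varphi(E)$ is a divisor. Indeed, suppose that $a=\dim\varphi(E)\leq\dim Y-2$. Let $M$ and $H$ be very ample on $Y$ and $X$. Cut $X$ by $a$ general members of $\varphi^*|M|$ and $n-2-a$ general members of $|H|$. On the resulting smooth surface, $\varphi^*M$ has positive square, and $E$ restricts to a non-zero effective divisor orthogonal to it. By the Hodge index theorem this divisor has negative square, although $E$ is nef.

Next, let $(\Gamma,0)$ be a general germ of a smooth curve in $Y$, transversal to $\varphi(E)$ at a general point. Let $m$ be the multiplicity of $E$ in the fibre over $0$. A small loop around $E$ maps to $m$ times a small loop around $0$. Take a cover $\Gamma'\to\Gamma$ of degree $m$, totally ramified at $0$, and let $W$ be the normalization of $X\times_Y\Gamma'$. Near a general point of $E\cap\varphi^{-1}(0)$, the map $\varphi^{-1}(\Gamma)\to\Gamma$ is the $m$-th power of a local coordinate. So the smooth locus $W^{\rm sm}$ of $W\to\Gamma'$ meets the special fibre. After an \'etale base change it has a section, and the generic fibre of $W$ becomes an abelian variety.

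Let $\mathcal N\to\Gamma'$ be its N\'eron model \cite{BLR}. The N\'eron mapping property gives a morphism $W^{\rm sm}\to\mathcal N$. Since $\mathcal N$ is smooth, the rational map $\mathcal N\dashrightarrow X$ is a morphism. The composition is the natural map $W^{\rm sm}\to X$, which is quasi-finite. Hence the image in $X$ of the special fibre $\mathcal N_0$ has dimension $e=\dim\mathcal N_0$.

On the other hand, $X$ has no rational curves, so $\mathcal N_0\to X$ is constant on the cosets of any connected linear subgroup. Therefore every such subgroup is trivial, and the identity component of $\mathcal N_0$ is an abelian variety. Thus the family has good reduction over $\Gamma'$, and its monodromy there is trivial, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
The hypothesis implies $\rho(X)\geq2$. If some effective divisor is not nef, both conclusions follow from Theorem \ref{p4} ii). So assume that all effective divisors are nef. Then all big classes are ample, and the top self-intersection vanishes on the whole boundary of the nef cone.

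Fix an ample line bundle $H$. For $v\in N^1(X)_{\mathbb R}$, let $s(v)$ be the least real number such that $v+s(v)H$ is nef. The function $s$ is continuous, and $s(D)=0$. If $v$ is a rational class close to $D$, then the boundary class $v+s(v)H$ satisfies the hypotheses of Theorem \ref{t4}. By that theorem and Lemma \ref{l51}, $X$ has a non-trivial contraction whose general fibre is a K3 surface or an abelian variety of positive dimension. A projective K3 surface contains a rational curve \cite{MM}. In the other case we apply Lemma \ref{l52}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Since $\rho(X)=b_2(X)\geq2$ and the nef cone contains no line, an ample class $H$ is a sum $D_1+D_2$ of two classes on the boundary of the nef cone. By Theorem \ref{p4} i), $c_2(X)\cdot H>0$. So Theorem \ref{t2} applies to $D_1$ or to $D_2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
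Suppose that $X$ has no rational curve. By Theorem \ref{p4} ii) and Theorem \ref{t2}, both polynomials $D^n$ and $c_2(X)\cdot D^{n-2}$ vanish on the boundary of the nef cone, which has codimension one. The second polynomial is non-zero by Theorem \ref{p4} i). The first is irreducible and has larger degree, so the two are coprime. Their common zero set then has codimension at least two, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Suppose that the ray of $D$ is irrational and $c_2(X)\cdot D^{n-2}\neq0$. If $D$ were big, a nearby rational class outside the nef cone would be big, and negative on the extremal ray of the cone of curves orthogonal to $D$. That ray would be rational by Theorem \ref{p4} ii), and so would the ray of $D$. Hence $D^n=0$, and $D$ spans one of the two boundary rays of the pseudoeffective cone. Let $L$ span the other.

Take $A_k$ from Lemma \ref{l32} and $F_k$ from Proposition \ref{p46}. For each $k$, some non-zero effective divisor is disjoint from the general fibre $F_k$. Its class is rational and not big, so it is a multiple of $L$. Thus $L|_{F_k}$ is numerically trivial.

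Fix an ample line bundle $H$, and write $A_k=\alpha_kH+\beta_kL$. Since $A_k/r_k\to D$ and $D$ is not proportional to $L$, we have $|\alpha_k|\to\infty$. Then
$$A_k^e\cdot F_k=|\alpha_k|^e\,H^e\cdot F_k\geq|\alpha_k|^e\longrightarrow\infty,$$
which contradicts Proposition \ref{p46}. This proves the first assertion.

If $n=3$, then $c_2(X)$ is a non-zero rational linear form on the plane $N^1(X)_{\mathbb R}$. So a ray on which it vanishes is rational as well.
\end{proof}

\section{An estimate for the second Chern class}

In this section we read Proposition \ref{p43} as a lower bound for the Seshadri constant.

\begin{proof}[Proof of Theorem \ref{t5}]
Let $\lambda>\varepsilon(H)$, and let $x$ be very general. Every non-zero effective divisor on $X$ is ample, so $X$ has no almost holomorphic fibration. By Proposition \ref{p43}, applied to $A=H$, there is an irreducible surface $S\subset\Sigma(x,2\lambda)$.

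Let $0<t<R$. We have $h^0(X,mH)\sim(mR)^3/6$, while vanishing to order greater than $mt$ at $x$ imposes asymptotically $(mt)^3/6$ conditions. So there is a $\Delta\in|H|_{\mathbb Q}$ with $\mult_x\Delta>t$. The class of $S$ is a positive integral multiple of $H$, and therefore
$$1\geq\mult_S\Delta\geq t-2\lambda .$$
Letting $t\to R$ and $\lambda\to\varepsilon(H)$, we obtain $\varepsilon(H)\geq(R-1)/2$. By Riemann-Roch, Kodaira vanishing and Lemma \ref{l31},
$$\frac{R^3}{6}+\frac{c_2(X)\cdot H}{12}=h^0(X,H)\leq\Big(1+\frac6{R-1}\Big)^3\frac{R^3}6 .$$
This is the stated inequality.
\end{proof}

\end{document}
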